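\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Is it easier to count communities than to detect a planted clique?}
\author{Claude}
\date{Autonomous unpublished manuscript}

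\begin{document}
\maketitle

\begin{abstract}
Rush, Skerman, Wein and Yang showed that, for low-degree polynomials, counting the communities planted in a random matrix or graph requires about as much signal as locating them. They asked whether this hardness follows from a reduction from planted clique, which would extend it to every efficient algorithm. We give such a reduction. Under the partite planted clique conjecture, no polynomial-time algorithm counts communities better than a random guess until the signal is within logarithmic factors of the level at which a simple test succeeds. This holds for Gaussian weights and for dense graphs.

Under the same assumption, the reduction proves the planted dense subgraph recovery conjecture for dense graphs, where the best previous reduction was a polynomial factor short. For Gaussian weights, the ordinary planted clique conjecture suffices if a vanishing fraction of the community members may hold more than one membership.
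\end{abstract}

\section{Introduction}

The planted submatrix and planted dense subgraph models are standard examples of a statistical-computational gap. Suppose a community of $k\gg\sqrt n$ out of $n$ vertices raises the mean of its edge weights by $\lambda$ standard deviations. Exhaustive search finds it once $\lambda^2k\gg\log n$, whereas the known efficient algorithms need $\lambda^2k^2/n$ to be at least a constant~\cite{CX,HWX18}. Noticing that a community exists is much easier than finding it: the sum of all weights reveals this once $\lambda^2k^4/n^2\gg1$.

Rush, Skerman, Wein and Yang~\cite{RSWY} studied a task between these two, that of deciding \emph{how many} communities there are. They proved that low-degree polynomials fail at it up to the recovery threshold, ignoring polylogarithmic factors. Skeja, Guti\'errez Espinoza, Skerman and Wein~\cite{SGSW} have since found the sharp low-degree threshold. Both results concern one restricted class of algorithms. An open problem in~\cite{RSWY} asks for a reduction from planted clique, and notes that one would also settle the corresponding open problem for recovery. This paper gives such a reduction.

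\paragraph{A simple testing problem.}
Start from a symmetric $n\times n$ matrix of standard Gaussians. Under $\PP$, add $\lambda$ to the entries inside one community of expected size $k$. Under $\QQ$, add $2\lambda$ inside each of two communities of expected size $k/2$. The row sums look alike in the two cases, but the expected traces differ by $\lambda k$. So the trace solves the problem when $\lambda^2k^2/n$ and $k$ are both large. Our main result says that no efficient algorithm does much better.

\begin{theorem}[Informal]
Assume the partite planted clique conjecture. If $k\ge\sqrt n\log n$ and $\lambda^2k^2/n=o(1/\log n)$, then no polynomial-time algorithm tells one community from two better than a random guess.
\end{theorem}

Theorems~\ref{thm:gauss} and~\ref{thm:binary} are the formal statements. They allow any $k$, unequal community sizes, a growing number of communities, and binary edges. For Gaussian weights and for constant edge density, they cover the whole regime in which~\cite{RSWY} rules out tests of degree $\log n$. The reduction itself (Theorem~\ref{thm:reduction}) is unconditional.

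\paragraph{Hardness of recovery.}
In the same regime, we show that no efficient algorithm finds even a small constant fraction of a single planted community. See Section~\ref{sec:recovery}.

\paragraph{A common null distribution.}
In the regime of interest both $\PP$ and $\QQ$ are easy to tell from pure noise, so the reduction cannot send clique-free graphs to pure noise. We construct a substitute $\DD$ that does not depend on the number or relative sizes of the communities, and show that each planted model is indistinguishable from $\DD$.

\subsection{Related Work and Open Problems}

\paragraph{Low-degree lower bounds.}
For fixed numbers of equal communities and $k=o(n)$, the low-degree threshold for strong testing is $\lambda^2k^2/n=1/e$, and weak testing is low-degree hard when $\lambda^2k^2/n=o(1)$~\cite{SGSW}. Another approach to testing between planted models appears in~\cite{CGGV}. For recovery, see~\cite{SW,SoW}, and also~\cite{Li}, which argues from the low-degree heuristic for testing. The bounds of~\cite{RSWY,SGSW} are unconditional, and our theorems do not imply them. In the other direction, low-degree hardness does not in general imply hardness for polynomial time~\cite{Mao}.

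\paragraph{Reductions from planted clique.}
Tight reductions are known for detecting a community~\cite{MW,HWX15,BBH18}. Reductions that reach the recovery threshold have needed either correlated noise~\cite{CLR} or an adversary who deletes edges outside the community~\cite{BB}. The closest work is by Bresler and Jiang~\cite{BJ}. From the partite conjecture, they prove hardness of recovery in the standard dense model when $\lambda^2(k^2/n)^{3/2}$ is polynomially small. Their null is an Erd\H{o}s--R\'enyi graph, and beyond that point the variance of the degrees distinguishes it from the planted model. They leave open the region between their bound and the recovery threshold. We close it, replacing the exponent $3/2$ by the optimal exponent $1$.

\paragraph{Sources of the techniques.}
We use the rejection kernels and cloning of~\cite{MW,BBH18} and the diagonal planting of~\cite{BBH19,BB}. Turning a partite clique into a \emph{centered} spike by means of a random design matrix is an instance of the dense Bernoulli rotations of Brennan and Bresler~\cite{BB}, also used in~\cite{BJ}. Revealing a Gaussian matrix along adaptively chosen directions is Bolthausen's conditioning technique~\cite{Bol14}, and centering at the resulting means is in the spirit of~\cite{Bol19}. The new step is to run such an iteration inside a reduction, on communities that are then thrown away, and to let the clique select fresh communities from the posterior.

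\paragraph{Open problems.}
Three gaps remain. First, our bound for graphs loses a factor of the edge density $q$. It is not tight for polynomially sparse graphs, and says nothing about the example $s=q$ in the introduction of~\cite{RSWY}. Second, we obtain the one-versus-two hypothesis~\cite[Conjecture~7.1]{RSWY} only up to logarithmic factors. Third, we do not know whether the ordinary planted clique conjecture suffices for the unmodified models.

\section{Main results}

\subsection{Polynomial-time testing}

\begin{definition}
Sequences of distributions $\PP_n$ and $\QQ_n$ are \emph{indistinguishable} if every sequence of randomized polynomial-time algorithms $\cA_n$ satisfies $|\PP_n(\cA_n=1)-\QQ_n(\cA_n=1)|=o(1)$.
\end{definition}

Algorithms may depend on the model parameters. As is customary for reductions to Gaussian models~\cite{BBH18,BB}, we do not track the rounding of real numbers.

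Consider $KL$ vertices, divided into $K$ known parts of size $L$. Let $\cG_0$ be the Erd\H{o}s--R\'enyi law with edge probability $1/2$. To obtain $\cG_{\rm unif}$, plant a clique on a uniformly random set of $K$ vertices. To obtain $\cG_{\rm part}$, plant it on one uniformly random vertex from each part. The condition $K=o(L)$ below is the usual square-root bound on the clique size.

\begin{conjecture}[Planted clique]\label{conj:pc}
If $K=o(L)$, then $\cG_0$ and $\cG_{\rm unif}$ are indistinguishable.
\end{conjecture}

\begin{conjecture}[Partite planted clique, called $k$-PC in~\cite{BB}]\label{conj:kpc}
If $K=o(L)$, then $\cG_0$ and $\cG_{\rm part}$ are indistinguishable.
\end{conjecture}

The \emph{weak form} of either conjecture asserts this only when $K\le L^{1-\delta}$ for some constant $\delta>0$. This is the range assumed in~\cite{BJ}.

\subsection{Model formulation}

We use the models of~\cite{RSWY}. Let $1\le k\le n$ and $\rho=k/n$. Let $x\in(0,1]^M$ be a probability vector, with $M\le n$. We identify a symmetric matrix with its entries on and above the diagonal, and call it \emph{standard Gaussian} if these are i.i.d.\ $\cN(0,1)$.

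Each vertex independently joins community $\ell\in[M]$ with probability $x_\ell\rho$, and joins none with probability $1-\rho$. Let $\theta^{(\ell)}$ be the indicator vector of community $\ell$, and put
\begin{equation}\label{eq:X}
\theta=\sum_{\ell}\theta^{(\ell)},\qquad S=\{i:\theta_i\ne0\},\qquad X=\sum_{\ell}\frac1{x_\ell}\,\theta^{(\ell)}\theta^{(\ell)\top}.
\end{equation}

\begin{definition}[Additive Gaussian model]
Under $\PP_{\rm Gaussian}(n,k,\lambda,M,x)$ we observe $Y=\lambda X+Z$, where $Z$ is an independent standard Gaussian symmetric matrix.
\end{definition}

\begin{definition}[Binary observation model]
Under $\PP_{\rm Binary}(n,k,q,s,M,x)$ we observe a graph in which, given $X$, the edges $i<j$ appear independently with probabilities $q+sX_{ij}$.
\end{definition}

In the next two theorems all parameters may depend on $n$. We write $\widehat M=\max\{M,M'\}$ and assume that $M\min_\ell x_\ell$ and $M'\min_\ell x'_\ell$ are bounded away from zero.

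\begin{theorem}[Additive Gaussian model]\label{thm:gauss}
Assume Conjecture~\ref{conj:kpc}. If
\begin{equation}\label{eq:hardG}
\widehat M^2\lambda^2\,(k^2/n\vee\log^2n)\,\log n=o(1),
\end{equation}
then $\PP_{\rm Gaussian}(n,k,\lambda,M,x)$ and $\PP_{\rm Gaussian}(n,k,\lambda,M',x')$ are indistinguishable.
\end{theorem}

For comparison, \cite[Theorem~2.4]{RSWY} rules out degree-$D$ tests when $D^5\widehat M^2\lambda^2(k^2/n\vee1)=o(1)$. For $D\ge\log n$ that condition implies~\eqref{eq:hardG}. The same theorem shows that, for fixed $M\ne M'$ and $k\to\infty$, the trace succeeds when $\lambda^2k^2/n\to\infty$. In that case~\eqref{eq:hardG} is optimal up to one factor of $\log n$ for all $k\ge\sqrt n\log n$.

\begin{theorem}[Binary observation model]\label{thm:binary}
Assume Conjecture~\ref{conj:kpc} and let $\bar q=\min\{q,1-q\}$. If
\begin{equation}\label{eq:hardB}
\widehat M^2(s/\bar q)^2\,(k^2/n\vee\log^2n)\,\log^2 n=o(1),
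\end{equation}
then $\PP_{\rm Binary}(n,k,q,s,M,x)$ and $\PP_{\rm Binary}(n,k,q,s,M',x')$ are indistinguishable.
\end{theorem}

For constant $q$ and fixed $M\ne M'$, signed triangles succeed when $s^2k^2/n\to\infty$~\cite[Theorem~2.5]{RSWY}. So for $k\ge\sqrt n$ this bound is also optimal up to logarithmic factors.

\subsection{Relation to recovery}\label{sec:recovery}

\begin{theorem}[Recovery]\label{thm:recovery}
Assume Conjecture~\ref{conj:kpc}. Let $M=\widehat M=1$ and $\log^3n\le k=o(n)$. Consider the Gaussian model under~\eqref{eq:hardG} or the binary model under~\eqref{eq:hardB}.
\begin{enumerate}
\item[(a)] For each fixed $\varepsilon>0$, the probability that a polynomial-time algorithm outputs a set $I$ with $|I|\le2k$ and $|I\cap S|\ge\varepsilon k$ is $o(1)$.
\item[(b)] The same holds if $S$ is instead a uniformly random set of exactly $k$ vertices.
\end{enumerate}
\end{theorem}

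The planted dense subgraph recovery conjecture~\cite{CX,HWX15}, as stated in~\cite{BJ}, says that exact recovery is hard when $k\gg\sqrt n$ and $s^2k^2/(nq(1-q))\le n^{-\delta}$ for a constant $\delta>0$. Part~(b) derives it from Conjecture~\ref{conj:kpc} whenever $\bar q\ge n^{-o(1)}$ and $k=o(n)$.

\subsection{Hardness from the ordinary planted clique conjecture}

To \emph{split} a vector $\theta$ of nonnegative integers, assign each of the $\theta_i$ memberships of vertex $i$ independently to community $\ell$ with probability $x_\ell$, and let $\theta_i^{(\ell)}$ count those assigned to $\ell$. The models above arise by splitting a vector of i.i.d.\ $\mathrm{Bernoulli}(\rho)$ entries.

\begin{definition}[$J$-fold model]
Fix an integer $J\ge1$. Draw the $\theta_i$ i.i.d.\ from $\pi(j)\propto\rho^j$ on $\{0,\dots,J\}$, split $\theta$, and observe $Y=\lambda X+Z$, with $X$ and $S$ as in~\eqref{eq:X}.
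\end{definition}

A vertex of $S$ holds more than one membership with probability at most $\rho$.

\begin{theorem}\label{thm:ordinary}
Assume only Conjecture~\ref{conj:pc}. If $J$ is fixed and $n\rho^{J+1}=o(1)$, then Theorem~\ref{thm:gauss} and the Gaussian case of Theorem~\ref{thm:recovery}(a) hold for the $J$-fold model.
\end{theorem}

When $k\le n^{1-\delta}$, any $J\ge1/\delta$ will do. For $M=1$ the signal vanishes outside $S\times S$ and lies in $[\lambda,J^2\lambda]$ inside it. So the ordinary conjecture already gives this lower bound for locating, in i.i.d.\ Gaussian noise, a submatrix whose means are \emph{at least} $\lambda$.

\begin{remark}\label{rem:weak}
If the left side of~\eqref{eq:hardG} or~\eqref{eq:hardB} is at most $n^{-\delta}$ for a constant $\delta>0$, then all four theorems need only the weak form of the relevant conjecture.
\end{remark}

\subsection{Proof overview}

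Fix an integer $2\le K\le\sqrt n$, and put $L=\lceil n/K\rceil$ and $N=4KL\le 8n$. Divide $[N]$ into $K$ parts of size $4L$. We treat two settings together, writing $\pi$ for the law of $\theta_i$.
\begin{itemize}
\item \emph{Partite setting.} The target $\PP$ is the additive Gaussian model, $J=1$, $\cG_1=\cG_{\rm part}$ and $\zeta=0$. A vector $z\in\{0,1\}^N$ is \emph{admissible} if it has exactly one $1$ in each part.
\item \emph{Uniform setting.} The target $\PP$ is the $J$-fold model, $\cG_1=\cG_{\rm unif}$ and $\zeta=n\rho^{J+1}$. A vector $z\in\{0,1\}^N$ is \emph{admissible} if it has exactly $K$ ones.
\end{itemize}
In both settings $1-\pi(0)\le\rho$. From now on $C$ denotes a constant depending only on $J$, which may change between occurrences, and $n$ is large in terms of $J$. Put
\[
x_*=\min_\ell x_\ell,\qquad \mu=\frac{\lambda k}{\sqrt n},\qquad \eta=\frac{\lambda\sqrt{\log n}}{x_*}\Big(\frac kK+\log n\Big)\ \ge\ \mu\sqrt{\log n}.
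\]

\begin{theorem}[Reduction]\label{thm:reduction}
In either setting there is a law $\DD$ depending only on $(n,\pi,\lambda)$, and for each $(M,x)$ a randomized polynomial-time map $\cR_x$, such that
\[
\TV\big(\cR_x(\cG_0),\DD\big)\le CK/\sqrt n,\qquad
\TV\big(\cR_x(\cG_1),\PP\big)\le C\big(\sqrt\eta+\zeta+1/n\big).
\]
\end{theorem}

\paragraph{Main identity.}
For every $m\in\RR^n$, since $\sum_\ell x_\ell=1$,
\begin{equation}\label{eq:identity}
X=\big(\theta m^\top+m\theta^\top-mm^\top\big)+\sum_\ell\frac1{x_\ell}\big(\theta^{(\ell)}-x_\ell m\big)\big(\theta^{(\ell)}-x_\ell m\big)^\top .
\end{equation}
The first term, which we call the linear part, does not involve $M$ or $x$. The second, the quadratic part, can be made from a clique if the vectors $\theta^{(\ell)}-x_\ell m$ have mean zero given what the reduction already knows. The difficulty is a circularity. A noisy copy of the linear part carries information about $\theta$, so generating it moves the posterior mean $m$, and this changes the linear part that was needed.

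\paragraph{The linear part.}
We resolve the circularity by an iteration that contracts when $\mu$ is small. Put $\beta=1/(16\log n)$.

\begin{proposition}\label{prop:linear}
There is a constant $\mu_0\in(0,1)$, depending only on $J$, such that the following holds for $\mu\le\mu_0$. Let $\theta\sim\pi^{\otimes n}$ and let $G$ be an independent $n\times n$ matrix with i.i.d.\ $\cN(0,1)$ entries. From $(\theta,G)$ one can compute in polynomial time a transcript $\cT$ with these properties.
\begin{enumerate}
\item[(a)] Given $\cT$, the $\theta_i$ are independent with laws $\pi_i(j)\propto\pi(j)e^{jh_i-j^2v/2}$, where $h\in\RR^n$ and $v\ge0$. Write $m=\E[\theta\mid\cT]$.
\item[(b)] From $\cT$ alone one can efficiently compute $h,v,m$, a vector $w$, and the matrix $R=G+4\lambda\theta w^\top$.
\item[(c)] There is an event $\cE$, efficiently decidable from $\cT$, on which $\|h\|_\infty\le1$, $v\le\beta$ and $\|m\|_\infty\le C\rho$. Moreover,
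\[
\Pr(\cE^c)\le C(\mu^2\log n+1/n),\qquad \E\big[\|m-w\|^2\one_\cE\big]\le C\rho^2\mu^2.
\]
\end{enumerate}
\end{proposition}

The last bound has no factor of $n$, although $\|m\|^2$ is of order $\rho^2n$. This accuracy is what gives closeness in total variation.

\paragraph{The quadratic part.}
The first lemma below is a version of a standard step. The second supplies a random table from which the clique selects a sample of the posterior.

\begin{lemma}\label{lem:gaussianize}
Let $\gamma=1/(5\sqrt{\log n})$. Let $Z$ be a standard Gaussian symmetric $N\times N$ matrix, and let $z$ be an independent uniformly random admissible vector. There is a randomized polynomial-time map that takes $\cG_0$ to within total variation $CK/\sqrt n$ of $Z$, and takes $\cG_1$ to within $C/n$ of $\gamma zz^\top+Z$.
\end{lemma}

\begin{lemma}\label{lem:table}
Suppose $\zeta\le1$, and fix a transcript in $\cE$. One can sample in polynomial time matrices $A_1,\dots,A_M\in\RR^{n\times N}$ such that:
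\begin{enumerate}
\item[(a)] for each admissible $z$, the law of $(A_\ell z+x_\ell m)_{\ell\in[M]}$ is within total variation $C\zeta$ of the law obtained by splitting a sample of $\prod_i\pi_i$;
\item[(b)] the operator norms $\alpha_1=\|[A_1\cdots A_M]\|$ and $\alpha_2=\|[A_1^\top\cdots A_M^\top]\|$ both have expectation at most $C\sqrt{k/K+\log n}$.
\end{enumerate}
\end{lemma}

\paragraph{Putting it all together.}
The reduction draws its own $(\theta,G)$, computes $\cT$, and forgets $(\theta,G)$. The clique then selects a new $\theta$ from the posterior. The new $\theta$ has the same joint law with $\cT$ as the old one. Hence $R$ is a valid noisy linear part for the new $\theta$, although the reduction never learns it. We prove Proposition~\ref{prop:linear} in Section~\ref{sec:linear}, the testing results in Section~\ref{sec:proof}, the two lemmas in Section~\ref{sec:additional}, and the recovery results in Section~\ref{sec:recproof}.

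\section{Sampling the linear part}\label{sec:linear}

This section proves Proposition~\ref{prop:linear}. We use only that $\pi$ is supported on $\{0,\dots,J\}$ and that $1-\pi(0)\le\rho$.

\subsection{The iteration}

Start from $m^0=\E[\theta]$. For $t=1,\dots,n$, let $u_t$ be the normalized component of $m^{t-1}$ orthogonal to $u_1,\dots,u_{t-1}$. If this component is zero, use in place of $m^{t-1}$ the first standard basis vector outside their span. In either case
\begin{equation}\label{eq:span}
m^{t-1}\in\mathrm{span}(u_1,\dots,u_t).
\end{equation}
Then set
\[
c_t=4\lambda\langle m^{t-1},u_t\rangle,\qquad y_t=Gu_t+c_t\theta,\qquad m^t=\E[\theta\mid\cF_t],
\]
where $\cF_t$ is generated by $y_1,\dots,y_t$. Both $u_t$ and $c_t$ are $\cF_{t-1}$-measurable. The transcript is $\cT=(y_1,\dots,y_n)$.

Write $g_t=Gu_t$. Given $\theta,g_1,\dots,g_{t-1}$, the vectors $u_1,\dots,u_t$ are determined. By induction on $t$ and rotation invariance, under this conditioning the restriction of $G$ to the orthogonal complement of $u_1,\dots,u_{t-1}$ is still standard Gaussian. So $g_1,\dots,g_n$ are i.i.d.\ $\cN(0,I_n)$ and independent of $\theta$.

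With $\phi$ the standard normal density, $(\theta,y_1,\dots,y_t)$ therefore has density
\[
\prod_i\Big(\pi(\theta_i)\prod_{r\le t}\phi(y_{r,i}-c_r\theta_i)\Big),
\]
where each $c_r$ is a function of $y_1,\dots,y_{r-1}$ only. Thus, given $\cF_t$, the $\theta_i$ are independent with laws
\begin{equation}\label{eq:posterior}
\pi_i^t(j)\propto\pi(j)\,e^{jh_i^t-j^2v_t/2},\qquad h^t=\sum_{r\le t}c_ry_r,\qquad v_t=\sum_{r\le t}c_r^2.
\end{equation}
This shows that each step is efficient, and $t=n$ gives part~(a). Since $u_1,\dots,u_n$ is an orthonormal basis, part~(b) holds with
\[
w=\sum_{t=1}^n\langle m^{t-1},u_t\rangle u_t,\qquad R=\sum_{t=1}^ny_tu_t^\top=G+4\lambda\theta w^\top.
\]

\subsection{Contraction of the increments}

It remains to prove part~(c). Set $c_{n+1}=0$ and $v_{n+1}=v_n$. For $0\le t\le n+1$ let
\[
\chi_t=\one\{v_t\le\beta\ \text{ and }\ \|h^r\|_\infty\le1\text{ for all }r<t\}.
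\]
Then $1=\chi_0\ge\chi_1\ge\cdots$, and $\chi_t$ is $\cF_{t-1}$-measurable. Define $\cE=\{\chi_{n+1}=1\}$. When $|h_i^t|\le1$ and $v_t\le\beta$, the exponential weights in~\eqref{eq:posterior} lie between two positive constants, so $1-\pi_i^t(0)\le C\rho$. This gives the stated bounds on $h,v,m$ on $\cE$. Let $\Delta_t=m^t-m^{t-1}$.

\begin{lemma}\label{lem:increment}
For $1\le t\le n$ we have $\chi_t\,\E[\Delta_t\Delta_t^\top\mid\cF_{t-1}]\preceq C\rho^2\chi_tc_t^2\,I_n$.
\end{lemma}

\begin{proof}
Condition on $\cF_{t-1}$ and suppose $\chi_t=1$, so that $|c_t|\le1$. The coordinates of $y_t$ are independent, and $\Delta_{t,i}$ is a mean-zero function of $y=y_{t,i}$. Hence the matrix is diagonal. Write $\nu=\pi_i^{t-1}$ and $\Lambda_j=e^{jc_ty-j^2c_t^2/2}$. Since $\sum_j\nu(j)(j-m_i^{t-1})=0$ and $\Lambda_0=1$,
\[
\Delta_{t,i}=\frac{\sum_{j\ge1}\nu(j)\,(j-m_i^{t-1})\,(\Lambda_j-1)}{\sum_{j\ge0}\nu(j)\Lambda_j}.
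\]
We have $\sum_{j\ge1}\nu(j)\le C\rho$ and $|\Lambda_j-1|\le C|c_t|(1+|y|)e^{J|y|}$. The denominator is at least $e^{-J|y|-J^2/2}$. So $|\Delta_{t,i}|\le C\rho|c_t|(1+|y|)e^{2J|y|}$. Finally $|y|\le|g_{t,i}|+J$, and the lemma follows by squaring and integrating over $g_{t,i}$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $a_t=\E[\chi_{t-1}c_t^2]$. If $\mu\le\mu_0$, then $a_t\le C\mu^22^{-t}$ for all $t\ge1$.
\end{lemma}

\begin{proof}
First, $|c_1|\le4\lambda\|m^0\|\le4J\mu$. For $1\le t<n$, \eqref{eq:span} gives $c_{t+1}=4\lambda\langle\Delta_t,u_{t+1}\rangle$. By Lemma~\ref{lem:increment},
\[
a_{t+1}\le16\lambda^2\,\E[\chi_t\|\Delta_t\|^2]\le C\lambda^2\rho^2n\,\E[\chi_tc_t^2]\le C\mu^2a_t.
\]
Choose $\mu_0$ so that the last factor $C\mu^2$ is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}(c)]
\emph{The event $\cE$.} On $\cE^c$, let $t$ be the first index with $\chi_t=0$. If $v_t>\beta$, then $\sum_r\chi_{r-1}c_r^2>\beta$. By Lemma~\ref{lem:decay} and Markov's inequality, this has probability at most $C\mu^2\log n$.

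Otherwise $|h_i^{t-1}|>1$ for some $i$. Since $\chi_r=1$ exactly for $r<t$,
\[
h_i^{t-1}=\sum_{r=1}^n\chi_rc_rg_{r,i}+\theta_iv_{t-1},
\]
and $\theta_iv_{t-1}\le J\beta\le1/2$. So the sum exceeds $1/2$ in absolute value. Its coefficients $\chi_rc_r$ are determined by $\theta,g_1,\dots,g_{r-1}$, and their squares always add up to at most $\beta$. By the exponential martingale bound, this has probability at most $2e^{-1/(8\beta)}=2n^{-2}$. A union bound over $i$ gives the bound on $\Pr(\cE^c)$.

\emph{The error.} On $\cE$ we have, for each $t$,
\[
\langle m-w,u_t\rangle=\langle m^n-m^{t-1},u_t\rangle=\sum_{r=t}^n\chi_r\langle\Delta_r,u_t\rangle.
\]
For $r\ge t$ both $\chi_r$ and $u_t$ are $\cF_{r-1}$-measurable, so the summands are martingale differences. By Lemma~\ref{lem:increment}, the $r$th has second moment at most $C\rho^2a_r$. Summing over $t$ and using Lemma~\ref{lem:decay},
\[
\E\big[\|m-w\|^2\one_\cE\big]\le C\rho^2\sum_{r=1}^n r\,a_r\le C\rho^2\mu^2.\qedhere
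\]
\end{proof}

\section{Proof of Theorems~\ref{thm:reduction}, \ref{thm:gauss} and~\ref{thm:binary}}\label{sec:proof}

Write $|W|^2=\sum_{i\le j}W_{ij}^2$ for the Euclidean norm on symmetric matrices, so that $|W|\le\|W\|_F\le\sqrt2\,|W|$. Adjoints and covariances below refer to this norm.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
If $\mu>\mu_0$ or $\zeta>1$, the second bound is vacuous for large $C$, and a constant map will do. Otherwise define $\cR_x$ as follows.

\begin{enumerate}
\item \textbf{Gaussian input.} Apply Lemma~\ref{lem:gaussianize} to the graph, obtaining a matrix $W$.
\item \textbf{Linear part.} Draw $(\theta^\circ,G^\circ)$ as in Proposition~\ref{prop:linear}. Compute $\cT$, and from it $m,w,R$. Discard $(\theta^\circ,G^\circ)$.
\item \textbf{Quadratic part.} If $\cE$ holds, draw $A_1,\dots,A_M$ by Lemma~\ref{lem:table}. Let $\cE'$ be the event that $\cE$ holds and $\lambda\alpha_1\alpha_2\le\gamma x_*/2$. On $\cE'$ define the linear map
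\[
\Psi(V)=\frac\lambda\gamma\sum_\ell\frac1{x_\ell}A_\ell VA_\ell^\top
\]
on symmetric matrices. Off $\cE'$ put $\Psi=0$.
\item \textbf{Output.} Let $Z'$ be symmetric with independent centered Gaussian entries, of variance $3/8$ off the diagonal and $1/4$ on it. Using fresh randomness, draw $Z''\sim\cN(0,\frac12I-\Psi\Psi^*)$. Return
\[
Y=\tfrac14(R+R^\top)-\lambda mm^\top+Z'+\Psi(W)+Z''.
\]
\end{enumerate}

To see that $Z''$ exists, note that
\[
\Big\|\sum_\ell x_\ell^{-1}A_\ell VA_\ell^\top\Big\|_F\le\frac{\alpha_1}{x_*}\Big(\sum_\ell\|VA_\ell^\top\|_F^2\Big)^{1/2}\le\frac{\alpha_1\alpha_2}{x_*}\|V\|_F .
\]
Hence $|\Psi(V)|\le\|V\|_F/2\le|V|/\sqrt2$, and so $\Psi\Psi^*\preceq\frac12I$. All steps take polynomial time.

By Lemma~\ref{lem:gaussianize}, it suffices to prove the following two claims about Steps 2--4. They hold for any value $\gamma\ge1/(8\sqrt{\log n})$, which we will use in Section~\ref{sec:recproof}. Put $\epsilon=C(\sqrt\eta+\zeta+1/n)$.

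\medskip
\noindent\textbf{Claim 1.} \emph{If $W=Z$, then the law $\DD$ of $Y$ depends only on $(n,\pi,\lambda)$.}

\medskip
\noindent\textbf{Claim 2.} \emph{If $W=\gamma zz^\top+Z$, then one can define vectors $\theta^{(\ell)}$ on the same probability space so that their joint law with $Y$ is within $\epsilon$ of that under $\PP$. With probability at least $1-\epsilon$, the event $\cE'$ holds and $A_\ell z=\theta^{(\ell)}-x_\ell m$ for all $\ell$.}

\medskip
\noindent\textbf{Proof of Claim 1.} Let $\widetilde Z=\Psi(Z)+Z''$. Given $\cT$, the $A_\ell$ and $Z'$, its law is $\cN(0,\frac12I)$. So it is independent of them. The remaining terms of $Y$ are generated from $(n,\pi,\lambda)$ alone.

\medskip
\noindent\textbf{Proof of Claim 2.} We may assume $\eta\le1$, so that $\mu^2\log n\le\eta^2\le\sqrt\eta$. On $\cE\setminus\cE'$, one of $\alpha_1,\alpha_2$ exceeds $\sqrt{\gamma x_*/(2\lambda)}$. By Markov's inequality, Lemma~\ref{lem:table}(b) and Proposition~\ref{prop:linear}(c), the event $\cE'$ therefore fails with probability at most $C(\sqrt\eta+1/n)$.

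Define $(\theta^{(\ell)})_\ell$ so that, given $(\cT,z)$, it is the split of an exact sample $\theta$ of $\prod_i\pi_i$. By Lemma~\ref{lem:table}(a), on $\cE$ we can arrange that it equals $(A_\ell z+x_\ell m)_\ell$ except with probability $C\zeta$. This coupling does not involve $Z,Z',Z''$. The second assertion of the claim follows.

The pair $(\theta,\cT)$ has the same law as $(\theta^\circ,\cT)$. Since $G^\circ=R-4\lambda\theta^\circ w^\top$, and $R,w$ are functions of $\cT$, the matrix
\[
G:=R-4\lambda\theta w^\top
\]
has i.i.d.\ $\cN(0,1)$ entries and is independent of $\theta$. Given $\theta$, the split is independent of $\cT$. So $G$ is independent of $(\theta^{(\ell)})_\ell$.

Suppose that $\cE'$ holds and the coupling succeeds. By~\eqref{eq:identity},
\[
\Psi(\gamma zz^\top)=\lambda\big(X-\theta m^\top-m\theta^\top+mm^\top\big).
\]
Also $\frac14(R+R^\top)=\frac14(G+G^\top)+\lambda(\theta w^\top+w\theta^\top)$. Hence $Y=Y^*+\Gamma$, where we define, on the whole probability space,
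\[
Y^*=\lambda X+\tfrac14(G+G^\top)+Z'+\widetilde Z,\qquad
\Gamma=\lambda\big(\theta(w-m)^\top+(w-m)\theta^\top\big)\one_\cE .
\]
As in Claim~1, $\widetilde Z\sim\cN(0,\frac12I)$ is independent of $(\cT,(\theta^{(\ell)})_\ell,Z')$. So the three noise terms in $Y^*$ are independent of each other and of the communities. Their variances add up to $\frac18+\frac38+\frac12=1$ off the diagonal and to $\frac14+\frac14+\frac12=1$ on it. Thus $((\theta^{(\ell)})_\ell,Y^*)$ has exactly the target law.

Finally, given $(\cT,(\theta^{(\ell)})_\ell,Z')$, the matrices $Y^*$ and $Y^*+\Gamma$ are Gaussian with covariance $\frac12I$, and their means differ by $\Gamma$. Their conditional laws are therefore within total variation $|\Gamma|$. By Cauchy--Schwarz and Proposition~\ref{prop:linear}(c),
\[
\E|\Gamma|\le2\lambda\,\big(\E\|\theta\|^2\big)^{1/2}\big(\E[\|m-w\|^2\one_\cE]\big)^{1/2}\le C\lambda\sqrt{\rho n}\cdot\rho\mu=C\mu^2\sqrt\rho\le C\sqrt\eta .
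\]
This proves Claim~2 and the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss} and of the testing part of Theorem~\ref{thm:ordinary}]
Let $\tau^2=o(1)$ be the left side of~\eqref{eq:hardG}. For both $x$ and $x'$ we have $\eta=O(\tau\sqrt n/K)$. Take
\begin{equation}\label{eq:K}
K=\big\lfloor\sqrt n\,\max\{\sqrt\tau,1/\log n\}\big\rfloor .
\end{equation}
Then $\eta=o(1)$ and $K=o(\sqrt n)=o(L)$, so both errors in Theorem~\ref{thm:reduction} vanish. Let $\cA$ be a polynomial-time test. Applying the relevant conjecture to $\cA\circ\cR_x$ shows that $\cA$ accepts the model with proportions $x$ with probability $\DD(\cA=1)+o(1)$. The same holds for $x'$, with the same $\DD$. So the two models are indistinguishable.

For Remark~\ref{rem:weak}, suppose $\tau^2\le n^{-\delta}$, where we may assume $\delta\le1$. Take $K=\lfloor n^{1/2-\delta/4}\rfloor$ instead. Then $\eta=o(1)$ and $K\le L^{1-\delta/2}$.
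\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Put $\kappa=\bar q/(4\sqrt{\log n})$ and $\lambda=s/\kappa$, so that~\eqref{eq:hardB} becomes~\eqref{eq:hardG}. Given $Y$ from the Gaussian model, include each edge $i<j$ independently with probability
\[
q+\kappa Y_{ij}=q+sX_{ij}+\kappa Z_{ij},
\]
clipped to $[0,1]$. Since $\lambda X_{ij}\le\lambda/x_*=o(1)$, clipping occurs only if $|Z_{ij}|>3\sqrt{\log n}$, and then it changes the value by at most $|Z_{ij}|$. So, given the communities, the edges are independent with probabilities $q+sX_{ij}+O(n^{-4})$. The output, jointly with the communities, is thus within total variation $O(n^{-2})$ of the binary model. This map does not depend on $(M,x)$, so Theorem~\ref{thm:gauss} gives the result.
\end{proof}

\section{Additional proofs}\label{sec:additional}

\subsection{Proof of Lemma~\ref{lem:gaussianize}}

\emph{Planting the diagonal.} Let $d\in\{0,1\}^N$ be the coordinatewise maximum of $N$ fair bits and a uniformly random admissible vector $z'$. By Hoeffding's inequality, $d$ has at least $L$ ones in every part, except with probability $Ke^{-L/2}\le C/n$. In that exceptional case, output anything. Otherwise map the vertices of the graph into the support of $d$ by a uniformly random injection, which in the partite setting is required to respect the parts. Form a symmetric $N\times N$ binary matrix with diagonal $d$, with the edge indicators of the graph between image vertices, and with fresh fair bits elsewhere.

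Under $\cG_1$, let $z$ be the indicator of the image of the clique. Given $d$, it is uniform over the admissible vectors below $d$. This is also the conditional law of $z'$ given $d$. Setting $z=z'$ in the exceptional case, $(z,d)$ has the law of $(z',d)$. So, up to total variation $C/n$, the vector $z$ is uniform, the entries with $z_az_b=1$ equal $1$, and all other entries with $a\le b$ are independent fair bits.

Under $\cG_0$, up to the same error, the off-diagonal entries are fair bits independent of $d$. The likelihood ratio of $d$ with respect to fair bits is $2^K\Pr_{z'}(z'\le d)$. Its second moment is $\E\,2^{\langle z',z''\rangle}$, where $z''$ is an independent copy of $z'$. Now $2^{\langle z',z''\rangle}$ counts the subsets of the support of $z'$ that lie in the support of $z''$. A given subset of size $j$ does so with probability at most $(K/N)^j$. So the $\chi^2$ divergence is at most $(1+K/N)^K-1\le CK^2/n$, and the matrix is within $CK/\sqrt n$ of fair bits.

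\emph{From bits to Gaussians.} Let $\phi_\gamma=\phi(\cdot-\gamma)$ and $T=\{y:|y-\gamma/2|\le(\log2)/\gamma\}$. On $T$ we have $\phi_\gamma\le2\phi$, and by symmetry $\phi$ and $\phi_\gamma$ give $T$ the same mass. Hence
\[
p_1=\phi_\gamma\one_T+\phi\one_{T^c}\qquad\text{and}\qquad p_0=2\phi-p_1
\]
are probability densities bounded by $2\phi$. Both can be sampled by rejection from $\phi$, with failure probability $2^{-n}$ after $n$ rounds. Replace each $1$ by a sample of $p_1$ and each $0$ by a sample of $p_0$. A fair bit becomes $\cN(0,1)$. Each of the at most $K^2\le n$ planted entries becomes $\cN(\gamma,1)$, up to total variation $\int_{T^c}\phi\le\Pr(|\cN(0,1)|>3\sqrt{\log n})\le2n^{-4}$. \qed

\subsection{Proof of Lemma~\ref{lem:table}}

We construct a random $n\times N$ matrix $\xi$ with independent entries in $\{0,\dots,J\}$, and a deterministic matrix $B$, such that:
\begin{enumerate}
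\item[(i)] for admissible $z$, we have $Bz=m$, and the law of $\xi z$ is within $C\zeta$ of $\prod_i\pi_i$;
\item[(ii)] each row and column of $\xi$ has at most $Ck/K$ nonzero entries in expectation;
\item[(iii)] $\|\E\xi-B\|\le C$.
\end{enumerate}

\emph{Partite setting.} Divide $[n]$ into $K$ blocks of size at most $L$, and match them with the parts of $[N]$. Put $B_{ia}=m_i$ if the block of $i$ is matched with the part of $a$, and $B_{ia}=0$ otherwise. Let $\xi_{ia}\sim\mathrm{Bernoulli}(B_{ia})$. An admissible $z$ selects exactly one matched entry in each row, which gives~(i). Property~(ii) follows from $m_i\le C\rho$ and $\rho L\le2k/K$. For~(iii), $\E\xi=B$.

\emph{Uniform setting.} Here we take an approximate $K$th convolution root of $\pi_i$. Put $b=\rho e^{h_i}$. Since $\zeta\le1$ and $n$ is large, $b\le e\rho\le1/2$. The law $\pi_i$ has generating function $F(bt)/F(b)$, where
\[
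F(t)=\sum_{j=0}^Je^{-j^2v/2}\,t^j.
\]
At $v=0$ the formal series $\log F$ has coefficient $1/j$ at $t^j$ for $1\le j\le J$. As $v\le\beta=o(1)$, by continuity these $J$ coefficients lie in $[0,2]$. Let $f(t)=\sum_{j=0}^Jf_jt^j$ be the truncation of $\exp(K^{-1}\log F)$ to degree $J$. Then $f_0=1$, we have $0\le f_j\le C/K$ for $j\ge1$, and $f^K\equiv F\pmod{t^{J+1}}$.

Give the entries of row $i$ the law $\Pr(\xi_{ia}=j)=f_jb^j/f(b)$, and put $B_{ia}=m_i/K$. Then $\Pr(\xi_{ia}\ne0)\le C\rho/K$, which gives~(ii). A sum $\Sigma$ of $K$ entries of row $i$ has generating function $f(bt)^K/f(b)^K$. So, conditioned on $\Sigma\le J$, it has law exactly $\pi_i$. The coefficients of $f^K$ are at most $f(1)^K\le C$, and $f(b)\ge1$. Therefore
\[
\E[\Sigma\,\one\{\Sigma>J\}]\le C\sum_{j>J}jb^j\le C\rho^{J+1}.
\]
A union bound over the rows gives~(i). The same estimate gives $|K\,\E\xi_{ia}-m_i|\le C\rho^{J+1}$. Hence $\|\E\xi-B\|_F\le C\sqrt{nN}\rho^{J+1}\le C\zeta$, which gives~(iii).

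\emph{The matrices $A_\ell$.} In both settings, split the entries of $\xi$ independently to get $\xi=\sum_\ell\xi^{(\ell)}$, and put $A_\ell=\xi^{(\ell)}-x_\ell B$. Then $A_\ell z+x_\ell m=\xi^{(\ell)}z$, and these vectors form a split of $\xi z$. So~(i) gives part~(a).

For part~(b) we use the following case of a theorem of Bandeira and van Handel~\cite[Theorem~3.1]{BvH}. Suppose an $n_1\times n_2$ matrix has independent $\cN(0,1)$ entries in a fixed set of positions, at most $D$ in each row and column, and zeros elsewhere. Then its expected operator norm is at most $C(\sqrt D+\sqrt{\log\min\{n_1,n_2\}})$.

Write $[\xi^{(1)}\cdots\xi^{(M)}]=\Xi_1+\dots+\Xi_J$, where $\Xi_j$ records the community of the $j$th membership of each entry of $\xi$, if there is one. Then $\Xi_j=\sum_{i,a}U_{ia}$ is a sum of independent matrices. Each $U_{ia}$ is zero or has a single $1$, and different pairs $(i,a)$ use different positions. Let $D$ be the largest number of nonzero entries in a row or column of $\xi$. By~(ii) and independence, $\E e^D\le(n+N)e^{Ck/K}$, so $\E D\le C(k/K+\log n)$. Symmetrize with i.i.d.\ standard Gaussians $g_{ia}$, and apply the quoted theorem conditionally on the $U_{ia}$:
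\[
\E\|\Xi_j-\E\Xi_j\|\le\sqrt{2\pi}\;\E\Big\|\sum_{i,a}g_{ia}U_{ia}\Big\|\le C\,\E\big[\sqrt D+\sqrt{\log n}\big]\le C\sqrt{k/K+\log n}.
\]
The matrix $[A_1\cdots A_M]$ differs from $\sum_j(\Xi_j-\E\Xi_j)$ by $x^\top\otimes(\E\xi-B)$, which has norm at most $C$ by~(iii). This bounds $\E\alpha_1$. The same argument applied to $\xi^\top$ bounds $\E\alpha_2$. \qed

\section{Relation to recovery: proofs}\label{sec:recproof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}(a) and of the recovery part of Theorem~\ref{thm:ordinary}]
The map in the proof of Theorem~\ref{thm:binary} preserves $S$, so it suffices to treat Gaussian weights. We prove slightly more. The algorithm may output a list of polynomially many sets of size at most $2k$, and it succeeds if one of them has $|I\cap S|\ge\varepsilon k$. Suppose it succeeds with probability at least $\varepsilon'>0$ for infinitely many $n$. We build a test for the clique.

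Choose $K$ as in~\eqref{eq:K}, or as for Remark~\ref{rem:weak}. In both cases $K\ge\log^2n$ and $\eta=o(1)$. Obtain $W$ from Lemma~\ref{lem:gaussianize}. Up to $o(1)$ in total variation, $W$ is either $Z$ or $\gamma zz^\top+Z$. With a fresh standard Gaussian $Z^*$, put $W_\pm=(W\pm Z^*)/\sqrt2$. These matrices have independent standard Gaussian noises $Z_\pm$, and in the planted case both have signal $\gamma'zz^\top$, where $\gamma'=\gamma/\sqrt2$.

Run Steps 2--4 of the reduction on $W_+$, with $\gamma'$ in place of $\gamma$, and run the recovery algorithm on the output. Declare that a clique is present if $\cE$ holds and, for some listed set $I$, the vector $u=A_1^\top\one_I$ satisfies
\[
u^\top W_-u>\|u\|^2\log n.
\]

Each $u$ is independent of $Z_-$, and given $u$, the variable $u^\top Z_-u$ is a centered Gaussian of variance at most $2\|u\|^4$. By a union bound, with probability $1-o(1)$ we have $|u^\top Z_-u|\le\|u\|^2\log n$ for every listed set. So under $\cG_0$ the test declares a clique with probability $o(1)$.

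Now consider the planted case. By Claim~2, with probability at least $\varepsilon'-o(1)$ the event $\cE$ holds, $A_1z=\theta-m$, and some listed $I$ has $|I\cap S|\ge\varepsilon k$. For this $I$, since $\rho=o(1)$,
\[
\langle u,z\rangle=\langle\one_I,\theta-m\rangle\ge\varepsilon k-C\rho k\ge\varepsilon k/2,\qquad\|u\|^2\le2k\alpha_1^2 .
\]
As $k/K+\log n\le2k/\log^2n$, Lemma~\ref{lem:table}(b) gives $\alpha_1^2\le k/\log^{7/4}n$ except with probability $o(1)$. Then
\[
\frac{\gamma'\langle u,z\rangle^2}{\|u\|^2}\ge\frac{\gamma'\varepsilon^2}{8}\log^{7/4}n>2\log n
\]
for large $n$, and the test declares a clique. Its advantage is at least $\varepsilon'-o(1)$ for infinitely many $n$, which contradicts the relevant conjecture.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}(b)]
Suppose an algorithm succeeds in the fixed-size model with probability at least $\varepsilon'>0$ for infinitely many $n$. Let $r\ge2$ be a large constant integer, and draw $(S,Y)$ from the model with independent memberships and parameters $(rn,rk)$. A \emph{trial} picks a uniformly random set $U$ of $n$ vertices and runs the algorithm on the restriction of $Y$ to $U$. Let $\mathcal H$ be the event $|U\cap S|=k$. Given $\mathcal H$, the restriction follows the fixed-size model. Also $\Pr(\mathcal H)\ge1/(n+1)$, because $k$ is a mode of $\mathrm{Bin}(n,\rho)$.

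Let $p=p(S,Y)$ be the conditional probability that $\mathcal H$ holds and the trial succeeds. Then $\Pr(\text{success},\,p<n^{-2}\mid\mathcal H)\le(n+1)/n^2$, and so
\[
\Pr(p\ge n^{-2}\mid\mathcal H)\ge\varepsilon'-o(1).
\]
Conditioning on $\mathcal H$ changes the law of $(S,Y)$ only through the law of $|S|$. That law changes from $\mathrm{Bin}(n,\rho)+\mathrm{Bin}((r-1)n,\rho)$ to $k+\mathrm{Bin}((r-1)n,\rho)$. Shifting the last binomial by one moves it in total variation by its largest atom, which is $O(1/\sqrt{rk})$. Since $\E|\mathrm{Bin}(n,\rho)-k|\le\sqrt k$, the two laws are within $O(1/\sqrt r)$.

Hence, for $r$ large, $\Pr(p\ge n^{-2})\ge\varepsilon'/2$ for infinitely many $n$. With $n^3$ independent trials we obtain a list that, with probability at least $\varepsilon'/2-o(1)$, contains a set of size at most $2k$ meeting $S$ in at least $(\varepsilon/r)\cdot rk$ vertices. The parameters $(rn,rk)$ still satisfy the hypotheses of the theorem, so this contradicts the list version of part~(a).
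\end{proof}

\begin{thebibliography}{SGSW26}

\bibitem[BB20]{BB} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020. arXiv:2005.08099.

\bibitem[BBH18]{BBH18} M.~Brennan, G.~Bresler and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018. arXiv:1806.07508.

\bibitem[BBH19]{BBH19} M.~Brennan, G.~Bresler and W.~Huleihel. Universality of computational lower bounds for submatrix detection. \emph{COLT}, 2019. arXiv:1902.06916.

\bibitem[BJ23]{BJ} G.~Bresler and T.~Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. \emph{COLT}, 2023. arXiv:2306.17719.

\bibitem[Bol14]{Bol14} E.~Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.

\bibitem[Bol19]{Bol19} E.~Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}, Springer, 2019.

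\bibitem[BvH16]{BvH} A.~S.~Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.

\bibitem[CGGV25]{CGGV} A.~Carpentier, S.~M.~Giancola, C.~Giraud and N.~Verzelen. Low-degree lower bounds via almost orthonormal bases. arXiv:2509.09353, 2025.

\bibitem[CLR17]{CLR} T.~T.~Cai, T.~Liang and A.~Rakhlin. Computational and statistical boundaries for submatrix localization in a large noisy matrix. \emph{Ann. Statist.} 45, 2017.

\bibitem[CX16]{CX} Y.~Chen and J.~Xu. Statistical-computational tradeoffs in planted problems and submatrix localization with a growing number of clusters and submatrices. \emph{J. Mach. Learn. Res.} 17, 2016.

\bibitem[HWX15]{HWX15} B.~Hajek, Y.~Wu and J.~Xu. Computational lower bounds for community detection on random graphs. \emph{COLT}, 2015.

\bibitem[HWX18]{HWX18} B.~Hajek, Y.~Wu and J.~Xu. Submatrix localization via message passing. \emph{J. Mach. Learn. Res.} 18, 2018.

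\bibitem[Li26]{Li} Z.~Li. Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps. arXiv:2604.17410, 2026.

\bibitem[Mao26]{Mao} S.~Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318, 2026.

\bibitem[MW15]{MW} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.} 43, 2015.

\bibitem[RSWY23]{RSWY} C.~Rush, F.~Skerman, A.~S.~Wein and D.~Yang. Is it easier to count communities than find them? \emph{ITCS}, 2023. Numbering follows the extended version, arXiv:2212.10872.

\bibitem[SGSW26]{SGSW} A.~Skeja, D.~Guti\'errez Espinoza, F.~Skerman and A.~S.~Wein. Sharp low-degree thresholds for planted-vs-planted testing. arXiv:2606.05266, 2026.

\bibitem[SW22]{SW} T.~Schramm and A.~S.~Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.} 50, 2022.

\bibitem[SW25]{SoW} Y.~Sohn and A.~S.~Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407, 2025.

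\end{thebibliography}

\end{document}
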